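\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\H{{\mathbb H}}
\def\PP{{\mathcal P}}
\def\proofend{\hbox to 1em{\hss}\hfill $\blacksquare$\bigskip}
\def\pf{\noindent{\bf Proof:} }

\begin{document}

\title{Euler characteristic of positively curved manifolds with logarithmic symmetry rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed simply connected manifold of even dimension $n$ with positive sectional curvature and symmetry rank $\geq\log_2 n$ has the Euler characteristic of a rank one symmetric space. This extends the conclusion of a theorem of Dessai from dimension eight to all even dimensions. If the odd Betti numbers vanish, or if the manifold is rationally elliptic, symmetry rank five suffices in every even dimension and forces the rational cohomology ring of $S^n$, $\C P^{n/2}$ or $\H P^{n/4}$. The number five is optimal. We also answer a question of Dessai about $G_2/SO(4)$.
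\end{abstract}

\section{Introduction}

This paper is concerned with the Euler characteristic of even dimensional manifolds with positive sectional curvature and torus symmetry. Manifolds are closed, and cohomology has rational coefficients unless we say otherwise. The symmetry rank of a Riemannian manifold is the dimension of a maximal torus in its isometry group.

Let $M$ be simply connected, positively curved and of even dimension $n$. Hsiang and Kleiner \cite{HK} showed that $\chi(M)$ is the Euler characteristic of a rank one symmetric space if $n=4$ and the symmetry rank is positive. Dessai \cite{De} obtained the same conclusion for $n=8$ and symmetry rank $\geq 2$. Amann and Kennard \cite{AK2} continued his work and obtained it for $n=10$, $14$, $16$ and symmetry rank $\geq 3$, $4$, $4$, respectively. In higher dimensions it has been known under linear bounds on the rank, such as Wilking's bound $\frac n4+1$ \cite{Wi}. Under the logarithmic bound $\log_{4/3}n$, Amann and Kennard \cite{AK1} proved an upper estimate for $\chi(M)$ of the form $n^{O(\log n)}$. We show that a smaller logarithmic bound gives Dessai's conclusion.

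\begin{theorem}\label{main}
Let $M$ be a simply connected positively curved manifold of even dimension $n$. If the symmetry rank of $M$ is $\geq\log_2 n$, then $\chi(M)$ is the Euler characteristic of an $n$-dimensional compact rank one symmetric space. For $n\neq 6,12$ it is enough that the symmetry rank is $\geq\min\{\frac n4,\log_2 n\}$.
\end{theorem}

The case $n=8$ is Dessai's theorem, and for $n\leq 16$ the statement collects known results. The new part is the range $n\geq 18$, where we find $\chi(M)\in\{2,\frac n4+1,\frac n2+1\}$. The positively curved flag manifolds of dimension $6$, $12$, $24$ have Euler characteristic $6$ and symmetry rank $2$, $3$, $4$. So the bound is sharp in these dimensions.

Dessai also determined the rational type of his manifolds under the assumption that they are rationally elliptic, i.e.\ that $\pi_*(M)\otimes\Q$ is finite dimensional. Here a bound independent of $n$ suffices.

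\begin{theorem}\label{elliptic}
Let $M$ be a simply connected positively curved manifold of even dimension $n$ and symmetry rank $\geq 5$. If the odd Betti numbers of $M$ vanish, or if $M$ is rationally elliptic, then $M$ has the rational cohomology ring of $S^n$, $\C P^{n/2}$ or $\H P^{n/4}$.
\end{theorem}

Kennard, Wiemeler and Wilking \cite[Cor.~D]{KWW} proved this for symmetry rank $\geq 7$. Combined with the work of Nienhaus \cite{Ni}, their argument needs rank $6$. The $24$-dimensional flag manifold shows that rank $4$ is not enough.

Both theorems rest on a statement about the \emph{one-skeleton} $M_1$ of a torus action, that is, the union of the orbits of dimension $\leq 1$.

\begin{theorem}\label{skeleton}
Let a torus of rank $\geq 5$ act effectively and isometrically on a simply connected positively curved manifold $M$ of even dimension $n$. Then every connected component of $M_1$ has Euler characteristic $2$, $\frac n4+1$ or $\frac n2+1$.
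\end{theorem}

Since $\chi(M)=\chi(M_1)$, it then remains to show that $M_1$ is connected. This is automatic if the odd Betti numbers vanish. In general we deduce it from Frankel's theorem, and only here the logarithm enters. We could not decide whether rank five suffices in Theorem \ref{main} as well (see Remark \ref{limit}).

For comparison, the inequality $\chi(M)>0$ is known for symmetry rank $\geq 5$ \cite{KWW}, $\geq 4$ \cite{Ni} and, by recent work of Nienhaus and Wulle, $\geq 3$ \cite{NW}. These papers determine the rational cohomology of each single fixed point component, and we rely on them. They do not bound the number of components unless the odd Betti numbers of $M$ vanish. According to a preprint of Wulle \cite{Wu}, even positivity fails for symmetry rank one.

We do not weaken Dessai's hypothesis in dimension eight, but we can sharpen his result on biquotients. He asked in \cite[Remark 4.3]{De} whether the last space in his list actually occurs.

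\begin{proposition}\label{G2}
The manifold $G_2/SO(4)$ has no metric of positive curvature and symmetry rank $\geq 2$. Hence a simply connected $8$-dimensional biquotient with such a metric is diffeomorphic to $S^8$, $\C P^4$ or $\H P^2$.
\end{proposition}

Section \ref{tools} fixes notation and states the results we use. In Section \ref{planes} we determine the fixed point components of subtori of corank two. Theorem \ref{skeleton} is proved in Section \ref{one} and Theorem \ref{main} in Section \ref{euler}. The last section contains the proofs of Theorem \ref{elliptic} and Proposition \ref{G2}.

\section{Tools from geometry and topology}\label{tools}

We begin with the geometric input. Let $X$ be a connected positively curved manifold, and let $N_1,N_2$ be connected totally geodesic submanifolds of codimensions $k_1\leq k_2$.

\bigskip\noindent
{\bf Intersection theorem (\cite{Fr}):} If $k_1+k_2\leq\dim X$, then $N_1\cap N_2\neq\emptyset$.

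\bigskip\noindent
{\bf Connectivity theorem (\cite{Wi}):} The inclusion $N_i\hookrightarrow X$ is $(\dim X-2k_i+1)$-connected. If $k_1+k_2\leq \dim X$, then $N_1\cap N_2\hookrightarrow N_2$ is $(\dim X-k_1-k_2)$-connected.

\bigskip
By theorems of Berger and Sugahara, an isometric torus action on $X$ has an orbit of dimension $\leq 1$, and a fixed point if $\dim X$ is even (see \cite{GS}). By Synge's theorem $X$ is simply connected if it is orientable and of even dimension. If $X$ is simply connected and an isometric circle action has a fixed point component of codimension two, then $X$ is diffeomorphic to a sphere or a complex projective space by Grove and Searle \cite{GS}.

Call an even dimensional manifold \emph{standard} if it is a point or has the rational cohomology ring of a sphere, of $\C P^k$ or of $\H P^k$. For a standard manifold $Q$ of positive dimension let $2d(Q)$ be the degree of the generator of $H^*(Q)$. Then
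$$\dim Q=2d(Q)\,(\chi(Q)-1),\qquad\text{and}\qquad d(Q)\leq 2\ \text{ if }\ \chi(Q)\geq 3 .$$

\begin{theorem}\label{fixed}
Let $F$ be a fixed point component of an effective isometric action of a torus of rank $s$ on an oriented positively curved manifold of even dimension.
\begin{enumerate}
\item {\rm \cite{Ni}} If $s\geq 4$, then $F$ is standard.
\item {\rm \cite[Theorem B]{NW}} If $s\geq 3$, then $F$ is standard or has the rational cohomology ring of $S^2\times\H P^k$ for some $k\geq 1$.
\end{enumerate}
\end{theorem}

The quoted papers state this for $s=4$ and $s=3$. For larger $s$ one passes to a generic subtorus, which has the same fixed point set.

From topology we use the formula $\chi(X)=\chi(X^T)$ for an action of a torus $T$, the localization theorem for $H_T^*(X)$ (see \cite[Ch.~III, IV]{Hs}), and the following two results.

\begin{theorem}\label{top}
Let a torus $T$ act smoothly on a connected manifold $X$ whose odd Betti numbers vanish.
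\begin{enumerate}
\item {\rm \cite{CS}} The restriction $H_T^*(X)\to H^*(X)$ is onto, the restriction $H_T^*(X)\to H_T^*(X^T)$ is injective, and its image equals the image of $H_T^*(X_1)$. In particular, all fixed points lie in one component of $X_1$.
\item {\rm \cite[Theorem C]{KWW}} Suppose that $X$ is oriented, that the action is effective of rank $\geq 4$, and that all fixed point components of subtori of corank two are standard. If $\chi(X)$ is the Euler characteristic of a compact rank one symmetric space of the same dimension, then $X$ is standard or a rational cohomology Cayley plane.
\end{enumerate}
\end{theorem}

We also need the Sylvester--Gallai theorem: if a finite subset of a real projective space is not collinear, then some projective line contains exactly two of its points.

\bigskip
{\it Until the end of Section \ref{euler}, $M$ is simply connected, positively curved and of even dimension $n$, and $T$ is a torus of rank $r\geq 5$ acting effectively and isometrically on $M$.}

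\bigskip
Let $\Lambda$ be the character lattice of $T$ and $R=H^*(BT)$, so that $\Lambda_\Q=H^2(BT)$. For $0\neq\alpha\in\Lambda_\Q$ let $T_\alpha$ be the subtorus of corank one annihilated by $\alpha$.

A \emph{face} is a connected component $X$ of $M^H$, for a closed subgroup $H\subset T$, which contains a $T$-fixed point. It is invariant, totally geodesic and of even dimension. The weights of $X$ at any of its fixed points generate the lattice $\Lambda_X$ of characters which vanish on the kernel of the action on $X$. We write $\langle X\rangle\subset\Lambda_\Q$ for their span and call its dimension the \emph{rank} of $X$.

A \emph{flat} is a component of $M^H$ for a subtorus $H$. Flats are orientable faces. Flats of rank $0$, $1$, $2$ are called \emph{vertices}, \emph{lines} and \emph{planes}. Thus the vertices are the components of $M^T$, and $M_1$ is the union of the lines. By Theorem \ref{fixed} all vertices and lines are standard. For a line $L$ we call $d(L)$ its \emph{degree} and $\langle L\rangle=\Q\alpha_L$ its \emph{direction}.

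The flats through a given vertex correspond bijectively to the subspaces of $\Lambda_\Q$ spanned by weights at this vertex. In particular, different lines through a vertex have different directions and span a plane. If $Q$ is a flat, the flats of the next higher rank which contain $Q$ form a finite spanning subset of the projective space of $\Lambda_\Q/\langle Q\rangle$. The normal bundle of $Q$ is the sum of its normal bundles in these flats.

The next lemma is the first step in \cite{NW}.

\begin{lemma}\label{transversal}
Let $Q$ be a flat of positive dimension and rank $s\leq r-3$. Then some flat of rank $s+2$ contains exactly two flats $Q',Q''\supset Q$ of rank $s+1$. If $\dim Q'\leq\dim Q''$, the inclusion $Q\hookrightarrow Q'$ is $(\dim Q)$-connected.
\end{lemma}

\pf The first statement is the Sylvester--Gallai theorem. In the flat of rank $s+2$ the submanifolds $Q'$ and $Q''$ meet transversally along $Q$. Now apply the connectivity theorem.\proofend

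For a vertex $F$ and an equivariant cohomology class $f$, let $f(F)\in R$ be the restriction of $f$ to a point of $F$. The following is a well known type of application of the localization theorem (cf.\ \cite{CS,Hs}).

\begin{lemma}\label{difference}
Let $F\neq F'$ be vertices in a flat $P$. Let $x\in H_T^{2j}(P)$ be such that $x(F)-x(F')$ divides $f(F)-f(F')$ for all $f\in H_T^*(P)$. Then
$$x(F)-x(F')=\lambda\prod_L\alpha_L^{d(L)},\qquad 0\neq\lambda\in\Q ,$$
where $L$ runs over the lines of $P$ joining $F$ and $F'$. In particular:
\begin{enumerate}
\item Any two vertices of a standard plane $P$ are joined by lines of $P$ of total degree $d(P)$.
\item A standard plane does not contain three vertices which are pairwise joined by three different lines of degree two.
\end{enumerate}
\end{lemma}

\pf For an invariant subspace $Y\supset F\cup F'$ let $I(Y)\subset R$ be the ideal of all $f(F)-f(F')$ with $f\in H_T^*(Y)$. It equals $R$ if $F$ and $F'$ lie in different components of $Y$. By the localization theorem it is nonzero if $Y$ is a flat. For a line $L$ the algebra $H_T^*(L)$ is generated over $R$ by a class of degree $2d(L)$ coming from the circle $T/T_{\alpha_L}$. Hence $I(L)=(\alpha_L^{d(L)})$.

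Let $g\in R$ be homogeneous and irreducible. After localizing at the prime ideal $(g)$, the ideal $I(P)$ agrees with $I(P^{T_g})$ if $g$ is linear, and with $I(P^T)=R$ otherwise. Since $I(P)$ is generated by $x(F)-x(F')$, this gives the formula.

For a standard plane take for $x$ a lift of the generator of $H^*(P)$. This proves Part 1. In Part 2 we would have $d(P)=2$, and the three differences of values of $x$ would give a linear relation between the squares of three pairwise independent linear forms. There is no such relation.\proofend

\section{Fixed point sets of corank two}\label{planes}

Call a plane \emph{twisted} if it has the rational cohomology ring of $S^2\times\H P^k$ with $k\geq 1$. By Theorem \ref{fixed} every plane is standard or twisted. It is asked in \cite{NW} whether the second ring occurs for fixed point components of $3$-tori. In this section we exclude it when two more circles act on the component.

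\begin{proposition}\label{standard}
Every plane is standard.
\end{proposition}

We first describe twisted planes.

\begin{lemma}\label{twisted}
Let $P$ be a twisted plane. Its vertices are points, and they fall into two classes, called levels, with the following properties.
\begin{enumerate}
\item Every vertex lies on exactly one line of $P$ joining the two levels. These special lines are $2$-spheres, there are at least two of them, and they all have the same direction.
\item The generator of $H^2(P)$ is nonzero on the special lines and zero on the other lines of $P$.
\item Two vertices of the same level are joined by lines of $P$ of total degree two.
\item Every vertex lies on at least three lines of $P$.
\end{enumerate}
\end{lemma}

\pf Let $c\in H_T^2(P)$ and $a\in H_T^4(P)$ lift the generators of $H^*(P)$. After adding an element of $\Lambda_\Q$ to $c$ we have $c^2\in R$. Restriction to a fixed point shows that $c^2=\gamma^2$ for some $\gamma\in\Lambda_\Q$.

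Let $C\subset T$ be a subtorus of corank $\leq 1$ on which $\gamma$ vanishes, and let $K$ be the quotient field of $H^*(BC)$. By the Leray--Hirsch and localization theorems, $H^*(P^C)\otimes K$ is free over the local ring $K[c]/(c^2)$, with basis $1,a,\dots,a^k$. So $c$ is nonzero on every component $Z$ of $P^C$. Since $c^2=0$, this restriction lies in $H^2(Z)$. As $Z$ is standard, it is a $2$-sphere.

If $\gamma=0$, all vertices and all lines of $P$ would have dimension two, which is absurd. So $\gamma\neq0$, and we take $C=T_\gamma$. The torus $T$ does not fix $Z$. Otherwise $c|_Z=u+\ell$ with $0\neq u\in H^2(Z)$ and $\ell\in\Lambda_\Q$, and $(u+\ell)^2=\gamma^2$ is impossible. Hence $Z$ is a line of direction $\gamma$, and $c$ takes the values $\gamma$ and $-\gamma$ at its two fixed points. There are $\chi(P)/2=k+1$ such lines, and they contain all vertices.

Define the levels by the value of $c$. On a line $L$ of another direction the differences of the values of $c$ are divisible by $\alpha_L$, so they vanish. This proves Parts 1 and 2. Part 3 is Lemma \ref{difference} with $x=a$. If a vertex lay on only two lines, the non-special one would be a fixed point component of codimension two for a circle action on $P$. This contradicts the theorem of Grove and Searle.\proofend

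\begin{lemma}\label{twoplanes}
Let $S$ be a special line of a twisted plane $P$, and let $X\supset P$ be a flat of rank three. Then $S$ lies in at least three planes of $X$.
\end{lemma}

\pf Suppose that $S$ lies only in $P$ and one other plane $Y$ of $X$. All lines and planes in this proof are understood to lie in $X$. The planes $P$ and $Y$ are transversal in $X$ along $S$, so $P\cap Y=S$ by the connectivity theorem. Let $p,p'$ be the vertices of $S$. Let $q,q'$ be the vertices of another special line $S'$ of $P$, with $q$ in the level of $p$.

Every line through $p$ or $p'$ lies in $P$ or in $Y$. So a plane through $p$ or $p'$ other than $P$ and $Y$ has only two lines at that vertex. By Lemma \ref{twisted} it is standard. Moreover no line joins $p$ to $q'$, or $p'$ to $q$, since $q,q'\notin Y$. With Lemma \ref{difference} we conclude:
\begin{equation}\tag{$*$}
\text{no plane other than $P$ contains $\{p,q'\}$ or $\{p',q\}$.}
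\end{equation}

Choose a line $L\subset P$ joining $p$ and $q$. By $(*)$, $S$ is the only line joining $p$ and $p'$, since another one would span with $L$ a plane different from $P$. For the same reason $S'$ is the only line joining $q$ and $q'$.

Choose a line $L'\neq S$ of $Y$ through $p$, and a vertex $l\neq p$ on it. Then $l$ is not contained in $P$. The plane spanned by $L$ and $L'$ is standard, so it contains a line $L''$ joining $q$ and $l$. By $(*)$, no line joins $l$ to $p'$ (consider it together with $L''$), and no line joins $l$ to $q'$ (consider it together with $L'$).

It follows that $Y$ and the plane $Z$ spanned by $S'$ and $L''$ are not standard, hence twisted. By Part 3 of Lemma \ref{twisted}, $S$ is special in $Y$ and $S'$ is special in $Z$. So $p,l$ lie in the same level of $Y$, and $q,l$ lie in the same level of $Z$.

Let $A$, $B$, $C$ be the sets of lines joining $p$ to $q$, $p$ to $l$, and $q$ to $l$, respectively. The members of $A$ lie in $P$ and those of $B$ lie in $Y$. So $A$ and $B$ both have total degree two. Any $\alpha\in A$ and $\beta\in B$ span a standard plane $\Pi_{\alpha\beta}$ in which they are the only lines through $p$. Hence $d(\alpha)=d(\beta)=d(\Pi_{\alpha\beta})$, and this is also the total degree of the members of $C$ in $\Pi_{\alpha\beta}$. For fixed $\alpha$, each member of $C$ spans with $\alpha$ a standard plane containing $p$ and $l$, and so lies in exactly one $\Pi_{\alpha\beta}$. Thus $C$ has total degree two. Consequently all members of $C$ lie in $Z$.

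Regard the directions as points of the projective plane of $\langle X\rangle$. We have shown that $C$ is collinear with the direction $\gamma$ of $S$ and $S'$.

If $A=\{\alpha\}$ and $B=\{\beta\}$, then $C$ lies on the projective line $\alpha\beta$, which misses $\gamma$. So $C$ is a single line of degree two, contrary to Part 2 of Lemma \ref{difference}.

Otherwise $A=\{\alpha_1,\alpha_2\}$ and $B=\{\beta_1,\beta_2\}$ form a complete quadrangle. Its diagonal point $\alpha_1\alpha_2\cap\beta_1\beta_2$ is $\gamma$. The two members of $C$ are the other diagonal points $\alpha_1\beta_1\cap\alpha_2\beta_2$ and $\alpha_1\beta_2\cap\alpha_2\beta_1$. In characteristic zero the three diagonal points are not collinear, a contradiction.\proofend

\noindent{\bf Proof of Proposition \ref{standard}:} Suppose $P$ is twisted, and let $S$ be one of its special lines. Since $r\geq 5$, Lemma \ref{transversal} applies to $P$ and gives flats $Q',Q''$ of rank three such that $P\hookrightarrow Q'$ is $6$-connected. So there is a class $c\in H^2(Q')$ with $c^2=0$ and $c|_S\neq 0$.

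Choose planes $P'\subset Q'$ and $Y\subset Q''$ through $S$, both different from $P$. Because of the class $c$, the plane $P'$ is twisted and $S$ is special in it. Let $X$ be the flat of rank three spanned by $P'$ and $Y$. Every weight of $X$ at a vertex of $S$ lies in $\langle X\rangle\cap\langle Q'\rangle=\langle P'\rangle$ or in $\langle X\rangle\cap\langle Q''\rangle=\langle Y\rangle$. So $P'$ and $Y$ are the only planes of $X$ through $S$. This contradicts Lemma \ref{twoplanes}.\proofend

\section{The one-skeleton}\label{one}

In this section we prove Theorem \ref{skeleton} in the following slightly more general form.

\begin{theorem}\label{skeleton II}
Let $Q$ be a flat of rank $\geq 2$, and let $\Gamma$ be a component of $Q\cap M_1$. Then $\chi(\Gamma)$ equals $2$, $\frac14\dim Q+1$ or $\frac12\dim Q+1$.
\end{theorem}

Note that $\chi(\Gamma)$ is the sum of the Euler characteristics of the vertices in $\Gamma$. We start with a count of lines. For manifolds without odd cohomology, the graph of the one-skeleton is analyzed in a similar way in \cite{GW} and \cite[Section 5]{KWW}.

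\begin{lemma}\label{count}
If $\Gamma$ contains only one vertex, then $\chi(\Gamma)=2$. Otherwise the total degree $D$ of the lines of $Q$ joining two vertices of $\Gamma$ is positive and does not depend on the two vertices, and
$$\dim Q=2D\,(\chi(\Gamma)-1).$$
\end{lemma}

\pf If $F$ is the only vertex, choose a line $L$ and a plane $P$ with $F\subset L\subset P\subset Q$. These standard manifolds have the same Euler characteristic, which is at least two, and increasing dimensions. So they cannot all have $d\leq 2$, and $\chi(F)=2$.

In general, two lines with a common vertex lie in a standard plane. Hence any two vertices $F\neq F'$ of $\Gamma$ are joined by a line of $Q$. Let $D(F,F')$ be the total degree of these lines.

Let $L\subset\Gamma$ be a line with at least two vertices. For a plane $P\supset L$ put $e(P)=d(P)-d(L)$, which is non-negative by Lemma \ref{difference}. Let $F\subset L$. Every other line of $Q$ through $F$ lies in exactly one plane $P$ with $L\subset P\subset Q$. Summing over these planes, Lemma \ref{difference} gives
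\begin{align}
D(F,F')&=d(L)+\sum_P e(P)&&\text{if }F'\subset L,\label{inside}\\
D(F,F')&=\sum_{P\supset F'}d(P)&&\text{if }F'\not\subset L.\label{outside}
\end{align}
The right hand sides do not depend on the choice of $F$ in $L$. Taking for $L$ a line through $F$ and $F''$, we get $D(F,F')=D(F'',F')$ for any three distinct vertices. So $D$ is constant.

Finally, $\dim Q-\dim L$ is the sum over $P$ of
$$\dim P-\dim L=2e(P)(\chi(L)-1)+2d(P)(\chi(P)-\chi(L)).$$
By \eqref{inside} and \eqref{outside} this sum equals
$$2(D-d(L))(\chi(L)-1)+2D(\chi(\Gamma)-\chi(L)).$$
Adding $\dim L=2d(L)(\chi(L)-1)$ gives the formula.\proofend

It remains to show that $D\leq 2$ if $\chi(\Gamma)\geq 3$. Neither $D$ nor $\chi(\Gamma)$ decreases when we replace $Q$ by $M$. So for the rest of the section let $\Gamma$ be a component of $M_1$, and assume that
$$\chi(\Gamma)\geq 3\quad\text{and}\quad D\geq 3 .$$

Let $L\subset\Gamma$ be a line with at least two vertices. We view the planes through $L$ as a finite spanning set $\PP$ in the real projective space of $\Lambda_\R/\langle L\rangle_\R$, which has dimension $r-2\geq 3$. Call $P\in\PP$ \emph{red} if $e(P)>0$. For a vertex $F\subset\Gamma$ outside $L$ let $\PP_F$ be the non-empty set of those $P\in\PP$ which contain $F$.

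Let $U$ be a projective subspace which meets $\PP_F$. Comparing \eqref{inside} and \eqref{outside} in the flat spanned by the planes in $U\cap\PP$, we get
\begin{equation}\label{star}
\sum_{P\in U\cap\PP_F}\bigl(d(L)+e(P)\bigr)=d(L)+\sum_{P\in U\cap\PP}e(P).
\end{equation}

The next lemma adapts an argument of Edelstein and Kelly \cite{EK}.

\begin{lemma}\label{EKlemma}
If $\Gamma$ has a vertex $F$ outside $L$, the red planes span a projective subspace of dimension at most two.
\end{lemma}

\pf Let $E$ be the union of $\PP_F$ and the set of red planes. Suppose that $E$ spans a subspace of dimension $\geq 3$. Project from some $P_0\in\PP_F$ and apply the Sylvester--Gallai theorem. We obtain two projective lines $U_1,U_2$ through $P_0$, each containing another point of $E$, whose span meets $E$ only in $U_1\cup U_2$.

In equation \eqref{star} for $U_i$ cancel $d(L)+e(P_0)$ on both sides. What is left is positive on at least one side, hence on both. So $U_i$ contains a point $P_i\neq P_0$ of $\PP_F$. The projective line through $P_1$ and $P_2$ contains no other point of $E$. For this line \eqref{star} gives $2d(L)=d(L)$, which is absurd.\proofend

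\begin{lemma}\label{bigline}
Every line in $\Gamma$ contains exactly two vertices, and these are points.
\end{lemma}

\pf Otherwise Lemma \ref{count} provides a line $L\subset\Gamma$ with at least two vertices and $\chi(L)\geq 3$. All planes through $L$ have $d(P)\leq 2$. Since $D\geq 3$, equation \eqref{inside} shows that $d(L)=1$ and that there are $D-1\geq 2$ red planes, each with $e(P)=1$.

A plane in $\PP$ which is not red has larger Euler characteristic than $L$, so it contains a vertex outside $L$. Such a plane exists. Indeed, by Lemma \ref{transversal} the inclusion of $L$ in some plane is $4$-connected, and this plane has $d=1$.

Let $V\subset\Lambda_\R/\langle L\rangle_\R$ be the linear span of the red planes. By Lemma \ref{EKlemma} some $P_0\in\PP$ is not contained in $V$. It is not red, so $P_0\in\PP_F$ for a vertex $F$ outside $L$. Let $v$ be a vector representing $P_0$, and let $B$ be the set of those points of the affine space $v+V$ which represent elements of $\PP_F$. Then $1\leq|B|\leq D$ by \eqref{outside}.

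Apply \eqref{star} to the projective line through a point of $B$ and a red plane. This line contains no other red plane, so the right hand side is $2$. The point of $B$ contributes $1$ to the left hand side, and the red plane would contribute $2$ if it belonged to $\PP_F$. So there is a second point of $B$ on this line. Thus every affine line of red direction which meets $B$ meets it twice.

Project $B$ generically to $\R^2$. The convex hull of the image is a polygon with at most $D$ corners. It has two edges in each of the $D-1$ red directions. Hence $2(D-1)\leq D$, a contradiction.\proofend

\noindent{\bf Proof of Theorem \ref{skeleton II}:} For vertices $p\neq q$ of $\Gamma$ let $V(p,q)\subset\Lambda_\R$ be the span of the directions of the lines joining them. Choose $p,q$ such that $V=V(p,q)$ has maximal dimension. If $L$ joins $p$ and $q$, the red planes through $L$ span $V/\langle L\rangle_\R$. By Lemma \ref{bigline} there is a vertex outside $L$, so $\dim V\leq 4<r$ by Lemma \ref{EKlemma}. Hence some line through $p$ has a direction $\beta\notin V$. Let $l$ be its other vertex.

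Let $A$, $B$, $C$ be the sets of directions of the lines joining $p$ to $q$, $p$ to $l$, and $q$ to $l$, viewed in the projective space of $\Lambda_\R$. They are pairwise disjoint, since no line has three vertices. Two points from different sets span a plane containing $p,q,l$. So the projective line through them meets all three sets.

Using the lines through $\beta$ we see that $C$ lies in $V+\R\beta$ but outside $V$. Using the lines through a point of $C$ we see the same for $B$. We may therefore regard $B$ and $C$ as subsets of the affine space $\beta+V$, with $A$ at infinity.

By the maximality of $\dim V$ there is a non-constant affine function $\psi$ on $\beta+V$ which vanishes on $B$. Since $A$ spans $V$, the function $\psi$ is non-constant in some direction of $A$. From every $c\in C$ one reaches $B$ in every direction of $A$. This shows first that $\psi(c)\neq0$, and then that $\psi$ is non-constant in all directions of $A$. So an affine line with direction in $A$ contains at most one point of $B$. By symmetry it contains at most one point of $C$.

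Consequently a plane containing $p,q,l$ contains exactly one line for each of the three pairs. By Lemma \ref{difference} these three lines have degree one. Therefore $|A|=|C|=D$.

Represent the points of $A$ by vectors on which the linear part of $\psi$ equals $1$. Then
$$B=c-\psi(c)A\qquad\text{for every }c\in C .$$
Comparing diameters, we see that $|\psi(c)|$ does not depend on $c$. Comparing barycenters, we see that $\psi(c)$ determines $c$. So $D=|C|\leq 2$, a contradiction.\proofend

\section{Euler characteristic}\label{euler}

For $n\geq 18$, Theorem \ref{main} will follow from Theorem \ref{skeleton} and the next result.

\begin{theorem}\label{connected}
If $r\geq 5$ and $n\leq 2^r$, then $M_1$ is connected.
\end{theorem}

Call a face \emph{split} if it meets two components of $M_1$. A split face $X$ contains fixed points in two components of $M_1$, because every component of $X^{T_\alpha}$ has even dimension and so contains a fixed point. We write $m(X)=\frac12\dim X$.

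\begin{lemma}\label{frankel}
Let $x,y$ be fixed points of a face $X$ which lie in different components of $M_1$. Let $X'\ni x$ and $X''\ni y$ be faces in $X$ with $m(X')+m(X'')\geq m(X)$. Then $X'$ or $X''$ is split.
\end{lemma}

\pf By the intersection theorem $X'\cap X''\neq\emptyset$. Its components are invariant and totally geodesic, so it contains a point of $M_1$. This point cannot lie in the components of both $x$ and $y$.\proofend

Large faces are found by averaging over involutions, as in \cite{Wi} and \cite[Lemma 2.1]{AK2}.

\begin{lemma}\label{average}
Let $X$ be a face of rank $s\geq 2$, let $x\in X$ be a fixed point, and let $G\cong(\Z/2\Z)^s$ be the $2$-torus of the torus acting effectively on $X$. For $\tau\in G$ let $X^\tau_x$ be the component of $X^\tau$ containing $x$.
\begin{enumerate}
\item Suppose $m(X)\leq 2^s-2$. If $\alpha$ is a weight of $X$ at $x$ which is non-trivial on $G$, there is $\tau\neq1$ with $\alpha(\tau)=1$ and $2m(X^\tau_x)\geq m(X)$.
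\item Suppose $m(X)<2(2^s-1)$. Then there is $\tau\neq1$ with $2m(X_x^\tau)\geq m(X)-1$.
\end{enumerate}
\end{lemma}

\pf Let $\alpha_1,\dots,\alpha_{m(X)}$ be the weights of $X$ at $x$, including the trivial ones. Put
$$g(\tau)=2m(X^\tau_x)-m(X)=\sum_i\alpha_i(\tau).$$
The sum of $g$ over a subgroup $K\subset G$ is $|K|$ times the number of $\alpha_i$ which are trivial on $K$.

For $K=G$ the sum over the $2^s-1$ elements $\tau\neq1$ is $\geq-m(X)$. This gives Part 2. For $K=G\cap\ker\alpha$ the sum over the $2^{s-1}-1$ elements $\tau\neq1$ is $\geq2^{s-1}-m(X)>-(2^{s-1}-1)$. This gives Part 1.\proofend

Note that a weight as in Part 1 always exists, since $G$ acts effectively on $X$.

\bigskip
\noindent{\bf Proof of Theorem \ref{connected}:} Put $h=2^{r-2}\geq 8$, so that $m(M)\leq 2h$. Suppose that $M$ is split, and let $N$ be a split face of minimal dimension.

By Theorem \ref{top}, Part 1, and the theorem of Grove and Searle, no circle in $T$ has a fixed point component of codimension two. So faces of rank $r-1$ have $m\leq 2h-2$, and faces of rank $r-2$ have $m\leq 2h-3$.

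\bigskip\noindent
{\em Claim 1}: $N$ has rank $r-2$ and $m(N)\geq h-1$. Every face $X\subsetneq N$ satisfies $2m(X)\leq m(N)-1$.

\bigskip\noindent
{\it Proof:} A face of rank $\leq r-3$ lies in a flat without odd cohomology by Theorem \ref{fixed}. So it is not split, by Theorem \ref{top}. Thus $N$ has rank $s\geq r-2$. If $m(N)\leq 2^s-2$, Lemmas \ref{average} and \ref{frankel} produce a smaller split face. Hence $m(N)\geq 2^s-1$, which leaves only $s=r-2$.

Now $m(N)\leq 2h-3<2(2^s-1)$. Let $x\in X$ be a fixed point, and choose a fixed point $y\in N$ in another component of $M_1$. By Lemma \ref{average} there is a face $X''\subsetneq N$ through $y$ with $2m(X'')\geq m(N)-1$. Neither $X$ nor $X''$ is split, so $m(X)+m(X'')\leq m(N)-1$ by Lemma \ref{frankel}. The claim follows.\quad\checkmark

\bigskip
Let $\gamma\notin\langle N\rangle$ be a weight of $M$ at a fixed point of $N$. Let $X_\gamma\supset N$ be the face belonging to the common kernel of the characters in $\Lambda_N\oplus\Z\gamma$. It has rank $r-1$. Put $k_\gamma=m(X_\gamma)-m(N)$.

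\bigskip\noindent
{\em Claim 2}: $2k_\gamma\geq m(N)+1$. If equality holds, there is a split face $N'\subset X_\gamma$ of the same dimension as $N$ which meets $N$ transversally at a fixed point.

\bigskip\noindent
{\it Proof:} The kernel of the action on $N$ has the same normal representation at all points of $N$. So at every fixed point of $N$ the face $X_\gamma$ has a weight congruent to $\pm\gamma$ modulo $\Lambda_N$. Since $m(X_\gamma)\leq 2^{r-1}-2$, we can apply Part 1 of Lemma \ref{average} to this weight. The resulting involution is non-trivial on $\Lambda_N$, so it acts non-trivially on $N$.

Do this at two fixed points of $N$ in different components of $M_1$. By Lemma \ref{frankel}, at one of them, say $x$, the resulting face $N'=(X_\gamma)^\tau_x$ is split. By the minimality of $N$ and by Claim 1,
$$m(N)\leq m(N')\leq m(N^\tau_x)+k_\gamma\leq\tfrac12(m(N)-1)+k_\gamma .$$
This is the inequality. In the case of equality $T_xN'$ contains the whole normal space of $N$ in $X_\gamma$.\quad\checkmark

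\bigskip
Choose two weights $\alpha,\beta$ at a fixed point of $N$ which are linearly independent modulo $\langle N\rangle$. Let $M'\supset N$ be the face belonging to the lattice $\Lambda_N\oplus\Z\alpha\oplus\Z\beta$. Then
$$2h\geq m(M')\geq m(N)+k_\alpha+k_\beta\geq 2m(N)+1 .$$
Together with Claim 1 this gives $m(N)=h-1$. Moreover $k_\alpha,k_\beta\geq h/2$ and $k_\alpha+k_\beta\leq h+1$, so we may assume that $k_\alpha=h/2$.

The face $M'$ has codimension $\leq 2$ in $M$, so it is simply connected by the connectivity theorem. A torus of rank $r$ acts effectively on it. Since $\Lambda_{M'}/\Lambda_N$ is torsion-free, $N$ is a flat of $M'$. In particular, $N$ is orientable. Theorem \ref{skeleton II}, applied in $M'$, shows that
\begin{equation}\label{twoorh}
\text{every component of $N\cap M_1$ has Euler characteristic $2$ or $h$,}
\end{equation}
because $\dim N=2h-2$ is not divisible by four.

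Let $N'\subset X_\alpha$ be given by the equality case of Claim 2, and put $W=N\cap N'$. Both $N$ and $N'$ have codimension $h$ in $X_\alpha$, and $\dim X_\alpha=3h-2$. By the connectivity theorem $W\hookrightarrow N$ is $(h-2)$-connected. So $W$ is connected, and it is a face of dimension $h-2$.

Claim 1 also applies to $N'$, which therefore has rank $r-2$. Since $N'$ has a weight outside $\langle N\rangle$, the rank of $W$ is $\leq r-3$. The flat of $M'$ with span $\langle W\rangle$ which contains $W$ is properly contained in $N$. By Claim 1 it equals $W$. So Theorem \ref{fixed} applies to $W$: its odd Betti numbers vanish, and $\chi(W)$ is $2$ or $h/2$.

We have $b_i(N)\leq b_i(W)$ for $i\leq h-2$, and the middle dimension $h-1$ of $N$ is odd. By Poincar\'e duality the even Betti numbers of $N$ add up to at most $2\chi(W)$. Since $N$ is split, Theorem \ref{top} shows that some odd Betti number of $N$ is nonzero. Hence
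$$\chi(N)<2\chi(W).$$
On the other hand $N\cap M_1$ has at least two components, so $\chi(N)\geq 4$ by \eqref{twoorh}. This excludes $\chi(W)=2$. If $\chi(W)=h/2\geq 4$, then the fixed points of $W$ lie in one component of $N\cap M_1$, by Theorem \ref{top}. This component has Euler characteristic $h$ by \eqref{twoorh}. So $\chi(N)>h=2\chi(W)$, again a contradiction.\proofend

\noindent{\bf Proof of Theorem \ref{main}:} Let $r$ be the symmetry rank. If $n\geq 18$, the hypothesis says that $r\geq 5$ and $n\leq 2^r$. By Theorems \ref{connected} and \ref{skeleton}, $\chi(M)=\chi(M_1)$ is the Euler characteristic of $S^n$, $\C P^{n/2}$ or $\H P^{n/4}$.

The case $n=2$ is clear. The remaining cases are known: $n=4$, $r\geq1$ by \cite{HK}; $n=6$, $r\geq 3$ by \cite{GS}; $n=8$, $r\geq2$ by \cite[Theorem 1.1]{De}; $n=12$, $r\geq 4$ by \cite{Wi}; and $n=10$, $r\geq 3$ as well as $n=14,16$, $r\geq 4$ by \cite[Theorems 5.1, 7.1, 8.1]{AK2}.\proofend

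\begin{remark}\label{limit}{\rm
By Theorem \ref{skeleton}, symmetry rank five would suffice in Theorem \ref{main} if $M_1$ were always connected. We do not know whether this is true. The following example shows that the argument with the intersection theorem cannot be improved by more than a factor of two in $n$.

Let $T^r$ act linearly on the sphere of dimension $n=2^{r+1}-2$, with the nonzero vectors of $\{0,1\}^r$ as weights. A proper sublattice contains at most $2^{r-1}-1$ of these vectors, so all proper faces have dimension $<n/2$. Glue two copies of the sphere after removing a tubular neighborhood of a free orbit from each. The result is a simply connected $T^r$-manifold with disconnected one-skeleton and Euler characteristic $4$. Its faces satisfy the conclusion of the intersection theorem. We do not claim that it has an invariant metric of positive curvature.}
\end{remark}

\section{Rationally elliptic manifolds}

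\noindent{\bf Proof of Theorem \ref{elliptic}:} By Theorem \ref{skeleton} we have $\chi(M)>0$. If $M$ is rationally elliptic, it follows that its odd Betti numbers vanish \cite{Ha}. So it suffices to treat the latter case.

By Theorem \ref{top}, Part 1, the one-skeleton is connected. Hence $\chi(M)$ is $2$, $\frac n4+1$ or $\frac n2+1$ by Theorem \ref{skeleton}. By Theorem \ref{fixed} and Proposition \ref{standard}, all fixed point components of subtori of corank two are standard. Now Theorem \ref{top}, Part 2, shows that $M$ is standard or a rational cohomology Cayley plane. The latter has $n=16$ and Euler characteristic $3$, which is not among the three possible values.\proofend

We end with the statement on biquotients in dimension eight.

\bigskip
\noindent{\bf Proof of Proposition \ref{G2}:} Let $M=G_2/SO(4)$. By \cite[\S17]{BH} the algebra $H^*(M;\Z/2\Z)$ has dimension seven and is generated by classes $u_2,u_3$ of degree $2$ and $3$, and $\chi(M)=3$. Since $H_2(M;\Z)=\pi_1(SO(4))=\Z/2\Z$, we have $Sq^1u_2=u_3$.

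Suppose a $2$-torus acts effectively and isometrically for some metric of positive curvature, and let $\sigma$ be an involution in it. Then $\sigma$ has a fixed point and acts trivially on cohomology. Since $H^1(M;\Z/2\Z)=0$, the class $u_2$ extends to $\sigma$-equivariant cohomology, and so does $u_3=Sq^1u_2$. Therefore $\dim H^*(M^\sigma;\Z/2\Z)=7$ (see \cite[Ch.~VII, Th.~1.6]{Br}).

By \cite[Corollary 2.1]{De}, a component of $M^\sigma$ of codimension two would force $H^*(M;\Z)$ to be concentrated in even degrees, which it is not. So by \cite[Lemma 3.2]{De} every component of $M^\sigma$ is homeomorphic to $S^4$, $\C P^2$, $S^2$ or a point. This gives
$$\dim H^*(M^\sigma;\Z/2\Z)=\chi(M^\sigma)=\chi(M)=3,$$
a contradiction. The second statement now follows from \cite[Corollary 1.4]{De}.\proofend

\end{document}
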